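\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{[\![#1]\!]}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{remark}[thm]{REMARK}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{definition}[thm]{DEFINITION}
\newtheorem{proposition}[thm]{PROPOSITION}

\title{On the null-controllability of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Boltzmann equation with angular cutoff on the torus $\T^d$, $d\geq2$, driven by a source located in an arbitrary open set. For hard potentials with exponent $0<\gamma<1$, every continuous nonnegative datum with Gaussian decay, however large, can be brought exactly to vacuum in arbitrarily short time. The control is bounded and continuous, and the solution stays nonnegative. For hard spheres the same holds for data of small density. The statement fails for $\gamma\leq0$, and the velocity moment of order $\gamma$ must in general blow up at the final time. In dimension three the gas can afterwards be made to converge to any centred Maxwellian. The proof combines the return method with absorption in the control region. Collisions with an injected hot gas take the place of a force field.
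\end{abstract}

\section{Introduction}
Let $\T^d:=\R^d/\Z^d$, $d\geq2$, and let $\omega\subset\T^d$ be open and nonempty. The subject of this article is the controlled Boltzmann equation
\begin{equation}\label{eq:B}
\left\{\begin{array}{ll}
\partial_tf+v\cdot\nabla_xf=Q(f,f)+1_\omega(x)G, & (t,x,v)\in(0,T)\times\T^d\times\R^d,\\
f(0,x,v)=f_0(x,v), & (x,v)\in\T^d\times\R^d.
\end{array}\right.
\end{equation}
The unknown $f\geq0$ is the phase-space density of a rarefied gas, and the control $G$ adds or removes particles in $\omega$. The collision operator is $Q(g,h):=Q^+(g,h)-g\,\nu[h]$, where
\begin{align*}
Q^+(g,h)(v)&:=\int_{\R^d}\int_{\Sph^{d-1}}|v-v_*|^\gamma\,b(\theta)\,g(v')h(v_*')\ud\sigma\ud v_*,\\
\nu[h](v)&:=\int_{\R^d}|v-v_*|^\gamma h(v_*)\ud v_*,
\end{align*}
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\quad v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma,\quad \cos\theta=\sigma\cdot\frac{v-v_*}{|v-v_*|}.
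\]
We assume that $b\geq0$ is integrable (angular cutoff), and we normalise it by $\int_{\Sph^{d-1}}b\ud\sigma=1$. The ranges $\gamma<0$, $\gamma=0$ and $0<\gamma<1$ describe soft potentials, Maxwell molecules and hard potentials. Hard spheres correspond to $\gamma=1$.

\subsection{Main results}
We ask whether an action confined to $\omega$ can empty the whole torus by a prescribed time, while $f$ remains nonnegative.

\begin{definition}
A \emph{solution} of \eqref{eq:B} is a continuous function $f$ such that $Q^+(f,f)$ and $f\nu[f]$ are given by absolutely convergent integrals and are continuous, and such that the equation holds along every line $t\mapsto(x+tv,v)$. It is \emph{regular} on a time interval if $|f|\leq Ce^{-\beta|v|^2}$ on that interval, for some $C,\beta>0$.
\end{definition}

\begin{thm}\label{thm:main}
Let $0<\gamma\leq1$. There is $\eps_*\in(0,+\infty]$, equal to $+\infty$ if $\gamma<1$ and depending only on $d,b,\omega$ if $\gamma=1$, with the following property. Let $T>0$ and let $f_0\in\C^0(\T^d\times\R^d)$ satisfy, for some $C_{\rm in},\beta_{\rm in}>0$,
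\begin{equation}\label{eq:data}
0\leq f_0(x,v)\leq C_{\rm in}e^{-\beta_{\rm in}|v|^2},\qquad\int_{\R^d}\sup_xf_0(x,v)\ud v<\eps_*.
\end{equation}
Then there are a control $G\in\C^0([0,T]\times\T^d\times\R^d)$, supported in $\omega$, and a solution $f\geq0$ of \eqref{eq:B} on $[0,T]$ such that
\[
f(T,\cdot,\cdot)=0.
\]
More precisely, $f$ and $G$ vanish on $[T_*,T]$ for some $T_*\in(0,T]$. On $[0,T_*)$, $f$ is regular on compact subintervals, and it is the only solution with this property. For $t<T_*$ and $k\geq0$,
\begin{gather}
\|f(t)\|_{L^1\cap L^\infty}\leq C(T_*-t)^2,\qquad\|G(t)\|_{L^1\cap L^\infty}\leq C(T_*-t),\label{eq:rates}\\
\iint|v|^kf(t,x,v)\ud x\ud v\leq C_k(T_*-t)^{2-3k/\gamma}.\label{eq:moments}
\end{gather}
\end{thm}

\begin{remark}
The control is a feedback $G=S-af$, where $S(t,x,v)\geq0$ and $a(t,x)\geq0$ are smooth for $t<T_*$. When $\gamma<1$, they depend on $f_0$ only through $C_{\rm in}$ and $\beta_{\rm in}$. Stopping slightly before $T_*$ gives approximate null-controllability by regular solutions, which have bounded energy.
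\end{remark}

The bound \eqref{eq:moments} is integrable in time exactly when $k<\gamma$. The next result shows that neither this threshold nor the assumption $\gamma>0$ can be improved. It applies to every nonnegative measurable $f$ which is absolutely continuous and satisfies \eqref{eq:B} along almost every line.

\begin{thm}\label{thm:obstruction}
Let $-d<\gamma\leq1$, $\gamma_+:=\max(\gamma,0)$ and $T>0$. Suppose that $f_0\geq0$ does not vanish almost everywhere on
\[
\mathcal U:=\{(x,v);\ x+tv\notin\overline\omega\ \text{ for all }t\in[0,T]\}.
\]
Then there are $c,C>0$ such that, for every control, every such $f$ and every $t\leq T$,
\begin{equation}\label{eq:lower}
\|f(t)\|_{L^1}\geq c\exp\Big(-C\int_0^t\iint(1+|v|)^{\gamma_+}f\ud x\ud v\ud s\Big).
\end{equation}
In particular, if $f(T)=0$, then the moment of order $\gamma_+$ is not integrable in time. For $\gamma\leq0$, no nonnegative solution of bounded mass reaches the vacuum.
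\end{thm}

If $\overline\omega\neq\T^d$, then $\mathcal U$ is open and nonempty, so the theorem covers all positive data, however small. Thus the unbounded energy of the solutions in Theorem \ref{thm:main} is forced by the problem.

Our last result concerns equilibria. Set $\mu_{\rho,\Theta}(v):=\rho(2\pi\Theta)^{-3/2}e^{-|v|^2/(2\Theta)}$.

\begin{thm}\label{thm:maxwellian}
Let $d=3$, $0<\gamma\leq1$ and $\rho,\Theta>0$, and let $b$ be bounded above and below by positive constants. The control of Theorem \ref{thm:main} has a continuous extension to $[0,\infty)$, vanishing for large times, for which the solution is global and nonnegative and satisfies
\[
\|f(t)-\mu_{\rho,\Theta}\|_{L^1\cap L^\infty}\leq Ce^{-c(t-T)},\qquad t\geq T.
\]
The constants $C,c>0$ do not depend on $f_0$ or $T$.
\end{thm}

\subsection{Previous work}
\subsubsection{Control of kinetic equations}
The nonlinear theory has dealt with mean-field models. O.~Glass \cite{Glass} proved exact controllability of the Vlasov-Poisson system, and O.~Glass and D.~Han-Kwan treated external forces \cite{GHK1} and the Vlasov-Maxwell system \cite{GHK2}. I.~Moyano obtained small-data results for the two-dimensional Vlasov-Stokes \cite{VS} and Vlasov-Navier-Stokes \cite{VNS} systems. In \cite{VS}, which is our starting point, a reference solution creates a field that sends every characteristic into $\omega$. The particles are absorbed there, and a fixed-point argument closes the construction. This scheme originates in \cite{Glass}.

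The controllability results that we know for collisional models concern linear equations. M.~Klibanov and M.~Yamamoto \cite{KY} and S.~Acosta \cite{Acosta} proved exact boundary controllability for linear transport with scattering, when the speeds are bounded away from zero. Kolmogorov equations are studied in \cite{BZ,LRM}, and the role of geometric control conditions in the decay of linear Boltzmann equations in \cite{BS,HKL}. The lack of a control theory for the Boltzmann equation itself is pointed out in \cite[Section 1.2]{Acosta}. To our knowledge, Theorem \ref{thm:main} is the first exact controllability result for the nonlinear equation, even for small data. It requires no geometric condition, and it respects the sign constraint, whereas the reference solutions of \cite{VS,VNS} change sign.

\subsubsection{A short review on the Boltzmann equation}
Bounded solutions exist for short times \cite{KS}. On the torus they are global near a Maxwellian \cite{Ukai,GMM}, and also for some perturbations of large amplitude which are small in an integral sense \cite{DHWY}. For general data one has the renormalised solutions of DiPerna and Lions \cite{DL}. Global existence of bounded solutions for large data is open; see \cite{HJKLP} for a recent discussion. We do not need it, because the control acts before the original gas has had time to evolve.

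We borrow several classical tools. These are Gaussian weights that decrease in time \cite{Lanford}, the space $L^1_vL^\infty_x$ \cite{GMM}, and Young-type bounds for $Q^+$ \cite{ACG}, which we derive from the change of variables in \cite{ADVW}.

\subsection{Strategy of the proof}
\subsubsection{Obstructions to controllability}
The linearisation of \eqref{eq:B} at the vacuum is free transport. It suffers from the two obstructions described in \cite{Glass,VS}, and the collisions add a third.
\begin{description}
\item[Small velocities] A slow particle far from $\omega$ does not arrive in time.
\item[Bad directions] Some lines never meet $\omega$.
\item[No force field] The characteristics are straight lines for every control, and the gain term keeps creating particles on the lines that miss $\omega$.
\end{description}

\subsubsection{The return method}
J.-M.~Coron's return method \cite{Coron} replaces the rest state by a nontrivial trajectory that begins and ends at rest. Since we cannot bend the characteristics, our trajectory knocks the particles off them. A gas of density $\delta$ and typical speed $V$ hits any given particle at a rate at least of order $\delta V^\gamma$. The particles leaving such collisions cross the torus at a rate of order $V$, and very few of them move in bad directions. Hence, if
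\[
\delta V^\gamma\gg1\qquad\text{and}\qquad\kappa:=\frac{V}{\delta V^\gamma}=\frac{V^{1-\gamma}}{\delta}\gg1,
\]
collisions happen quickly and their products can be absorbed in $\omega$ before they collide again. For $0<\gamma<1$ both conditions hold for large $V$, whatever $\delta$ is. For $\gamma=1$ the second one requires $\delta$ to be small.

\subsubsection{Strategy of the proof of Theorem \ref{thm:main}}
\begin{description}
\item[Step 1] We design one \emph{stage} of control: a hot gas is injected, left to collide, and absorbed. This multiplies a suitable norm by a fixed factor $\lambda<1$.
\item[Step 2] We repeat the stage with decreasing densities and increasing speeds. The durations are summable, and the state tends to zero faster than the absorption rate grows.
\end{description}
The use of infinitely many shrinking time intervals is familiar from parabolic control \cite{LR,CN}. Rescaling in order to reach large data already appears in \cite{Glass}.

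\subsubsection{Notation}
Except in Section \ref{sec:obstruction}, we assume $0<\gamma\leq1$. The map $\sigma\mapsto-\sigma$ exchanges $v'$ and $v_*'$. We may therefore replace $b(\theta)$ by $(b(\theta)+b(\pi-\theta))1_{\theta\leq\pi/2}$ without changing $Q(f,f)$, and we do so from now on. For $\theta_0\in(0,\pi/2)$ we write $Q^+=Q^+_<+Q^+_>$, according to whether $\theta\leq\theta_0$ or $\theta>\theta_0$. We set
\[
\varpi(\theta_0):=\int_{\theta\leq\theta_0}b\ud\sigma,
\]
which tends to $0$ with $\theta_0$.

For a continuous function $\phi(x,v)$, $\beta\geq0$ and $\eps>0$, we put $\phi^\sharp(v):=\sup_x|\phi(x,v)|$ and
\begin{gather*}
\|\phi\|_{1,\beta}:=\int_{\R^d}e^{\beta|v|^2}\phi^\sharp\ud v,\qquad\|\phi\|_{\infty,\beta}:=\sup_v\,e^{\beta|v|^2}\phi^\sharp(v),\\
N^\eps_\beta(\phi):=\|\phi\|_{1,\beta}+\eps\|\phi\|_{\infty,\beta}.
\end{gather*}
Finally, we fix $\chi\in\C_c^\infty(\omega)$ with $\chi\geq0$ and $\int\chi=1$. Note that $\|\chi\|_\infty\geq1$.

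\subsubsection{Structure of the article}
Section 2 contains the basic estimates. The controls are built in Section 3, and the controlled equation is solved in Section 4. Section 5 proves Theorems \ref{thm:main} and \ref{thm:obstruction}, and Section 6 proves Theorem \ref{thm:maxwellian}. Section 7 lists open questions. The Appendix deals with solutions close to equilibrium.

\section{Some remarks on the characteristics and the collisions}
We shall work with the rescaled equation
\begin{equation}\label{eq:Bk}
\partial_tf+\kappa v\cdot\nabla_xf=Q(f,f)-af+S,
\end{equation}
whose solutions are understood along the lines $t\mapsto(x+\kappa tv,v)$. Let $\delta,V>0$, $\ell:=\delta V^\gamma$ and $\kappa:=V^{1-\gamma}/\delta$. If $\tilde f$ solves \eqref{eq:Bk} with coefficients $(\tilde a,\tilde S)$, then
\begin{equation}\label{eq:scaling}
f(t,x,v):=\delta V^{-d}\tilde f\big(\ell(t-t_0),x,v/V\big)
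\end{equation}
solves the equation in \eqref{eq:B} with source $S-af$, where
\begin{equation}\label{eq:scalingcontrol}
a=\ell\,\tilde a\big(\ell(t-t_0),x\big),\qquad S=\ell\,\delta V^{-d}\tilde S\big(\ell(t-t_0),x,v/V\big).
\end{equation}
At corresponding times,
\begin{equation}\label{eq:scalingnorm}
N^{\eps}_{\beta/V^2}(f)=\delta\,N_\beta^{\eps V^{-d}}(\tilde f).
\end{equation}

If $A\geq0$ and $q$ are continuous, the solution of $\partial_tu+\kappa v\cdot\nabla_xu+Au=q$ is
\begin{equation}\label{eq:duhamel}
u(t,x,v)=E(0,t)\,u(0,x-\kappa tv,v)+\int_0^tE(s,t)\,q(s,x-\kappa(t-s)v,v)\ud s,
\end{equation}
where $E(s,t):=\exp\big(-\int_s^tA(s',x-\kappa(t-s')v,v)\ud s'\big)\in(0,1]$. In particular,
\begin{equation}\label{eq:linear}
N_\beta^\eps(u(t))\leq N_\beta^\eps(u(0))+\int_0^tN_\beta^\eps(q(s))\ud s.
\end{equation}

The geometry of $\omega$ enters only through the following lemma.

\begin{lemma}\label{lem:average}
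For $\varphi\in\C_c^\infty(\R)$, let
\[
D_\kappa^\varphi(v):=\sup_{x\in\T^d}\Big|\int\varphi(s)\chi(x+\kappa sv)\ud s-\int\varphi(s)\ud s\Big|.
\]
Then $D_\kappa^\varphi\leq(1+\|\chi\|_\infty)\|\varphi\|_{L^1}$, and $D^\varphi_\kappa(v)\to0$ as $\kappa\to\infty$ for almost every $v$.
\end{lemma}

\begin{proof}
The bound is clear. Expanding $\chi$ in Fourier series, we find
\[
D_\kappa^\varphi(v)\leq\sum_{k\in\Z^d\setminus\{0\}}|\hat\chi_k|\,\Big|\int\varphi(s)e^{2\pi i\kappa s\,k\cdot v}\ud s\Big|.
\]
For almost every $v$, no product $k\cdot v$ vanishes, and each integral then tends to zero. Since $\sum|\hat\chi_k|<\infty$, the sum tends to zero too.
\end{proof}

\begin{lemma}\label{lem:Q}
Let $0\leq\beta'<\beta$, $p\in\{1,\infty\}$ and $C_0:=1+2^{d/2}$. Then
\begin{align}
\|Q^+(g,h)\|_{p,\beta'}+\|g\nu[h]\|_{p,\beta'}&\leq C_0(\beta-\beta')^{-\gamma/2}\|g\|_{p,\beta}\|h\|_{1,\beta},\label{eq:Q1}\\
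\|Q^+_<(g,h)\|_{p,\beta'}&\leq C_0\varpi(\theta_0)(\beta-\beta')^{-\gamma/2}\|g\|_{p,\beta}\|h\|_{1,\beta},\label{eq:Q2}\\
\|Q^+_>(g,h)\|_{\infty,\beta'}&\leq\big(\sin\tfrac{\theta_0}2\big)^{-d}(\beta-\beta')^{-\gamma/2}\|g\|_{1,\beta}\|h\|_{\infty,\beta}.\label{eq:Q3}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal E:=|v|^2+|v_*|^2=|v'|^2+|v_*'|^2$. Since $|v-v_*|^2\leq2\mathcal E$ and $(2y)^{\gamma/2}\leq e^y$ for $y\geq0$,
\[
|v-v_*|^\gamma e^{\beta'|v|^2}\leq(\beta-\beta')^{-\gamma/2}e^{\beta\mathcal E}.
\]
This gives the bound on $g\nu[h]$, with constant $1$. It also reduces the other bounds to estimates on
\[
\iint b(\theta)\,\bar g(v')\,\bar h(v_*')\ud\sigma\ud v_*,\qquad\bar g:=e^{\beta|\cdot|^2}g^\sharp,\quad\bar h:=e^{\beta|\cdot|^2}h^\sharp.
\]
By the pre-postcollisional change of variables, the integral of this expression in $v$ is $\int b\ud\sigma\int\bar g\int\bar h$. This settles the case $p=1$.

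For $p=\infty$, fix $v$ and write $v_*=v+re$, with $e\in\Sph^{d-1}$. Then
\[
v_*'=v+r\,\frac{e-\sigma}2,\qquad v'=v+r\,\frac{e+\sigma}2,
\]
with $|e-\sigma|=2\cos\frac\theta2$ and $|e+\sigma|=2\sin\frac\theta2$. By rotation invariance of $\ud e\ud\sigma$, for fixed $\theta$ the direction of each vector $e\pm\sigma$ is uniformly distributed. Rescaling $r$, we obtain
\begin{align*}
\iint b\,\bar h(v_*')\ud\sigma\ud v_*&=\int\frac{b\ud\sigma}{\cos^d(\theta/2)}\int\bar h,\\
\iint b\,\bar g(v')\ud\sigma\ud v_*&=\int\frac{b\ud\sigma}{\sin^d(\theta/2)}\int\bar g.
\end{align*}
These identities remain true when $b$ is restricted to a range of angles. The first one and $\cos\frac\theta2\geq2^{-1/2}$ give \eqref{eq:Q1} and \eqref{eq:Q2}. The second one gives \eqref{eq:Q3}.
\end{proof}

If $g$ and $h$ are continuous in $(t,x,v)$ and bounded by a Gaussian, then $\nu[h]$ and $Q^+(g,h)$ are continuous. For continuous $b$ this follows from dominated convergence. The general case follows by approximation, since the bound on $Q^+$ in \eqref{eq:Q1} is proportional to $\|b\|_{L^1}$. In the sequel we set
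\[
c_0:=\frac1{24C_0}.
\]

\section{Construction of a reference trajectory}
Fix $Z\in\C_c^\infty(B(0,1))$ with $Z\geq0$ and $\int Z=1$. Choose $r_0\in(0,1)$ with $\|Z\|_\infty|B(0,r_0)|\leq1/4$, and set
\[
c_*:=\frac{r_0^\gamma}{16},\qquad K:=1+\|\chi\|_\infty N_1^1(Z).
\]
For $\tau>0$, let
\begin{equation}\label{eq:lambda}
\lambda:=e^{-c_*\tau},\qquad R:=\lambda^{-3/(2\gamma)}.
\end{equation}
As $\tau\to0$, the quantity $1-R^{-1}$ is equivalent to a positive multiple of $\tau$. Since $\gamma/2<1$, we can fix $\tau$ once and for all so that
\begin{equation}\label{eq:tau}
\tau\leq\frac1{8K},\qquad R\leq2,\qquad K\tau(1-R^{-1})^{-\gamma/2}\leq c_0.
\end{equation}
Let $\tau'\in(0,\tau/4)$ be a parameter, to be fixed in Section 5. Choose nonnegative functions $\eta\in\C_c^\infty(0,\tau/4)$ and $\alpha\in\C_c^\infty(\tau-\tau',\tau)$ with $\int\eta=1$ and $\int\alpha=1/\tau'$. A \emph{stage} is equation \eqref{eq:Bk} on $[0,\tau]$ with coefficients
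\begin{equation}\label{eq:stage}
\tilde S(t,x,v):=\eta(t)\chi(x)Z(v),\qquad\tilde a(t,x):=\alpha(t)\chi(x).
\end{equation}

\subsection{Low velocities and bad directions}
The injected gas hits all particles at a uniform rate, including those that never visit $\omega$.

\begin{proposition}\label{prop:hit}
There is $\kappa_1>0$ such that the following holds for $\kappa\geq\kappa_1$. If $f\geq0$ is a regular solution of a stage and $\|f(t)\|_{1,1/2}\leq2K$ on $[0,\tau]$, then
\[
\nu[f](t,x,v)\geq4c_*\qquad\text{on }[\tau/4,3\tau/4]\times\T^d\times\R^d.
\]
\end{proposition}

\begin{proof}
For $|v_*|\leq1$ we have $|v_*-u|^\gamma\leq1+|u|\leq2e^{|u|^2/2}$, so that $\nu[f](t,x,v_*)\leq4K$. Let $t\in[\tau/4,3\tau/4]$. At this time the injection is over and the absorption has not begun. Apply \eqref{eq:duhamel} with $A=\nu[f]+\tilde a$ and $q=Q^+(f,f)+\tilde S\geq\tilde S$. Since $e^{-4K\tau}\geq1/2$, we get
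\[
f(t,x,v_*)\geq\tfrac12Z(v_*)\big(1-D^\eta_\kappa(v_*)\big).
\]
By Lemma \ref{lem:average} and dominated convergence, $\int ZD_\kappa^\eta\leq1/4$ for $\kappa$ large. For any $v$, it follows that
\[
\nu[f](t,x,v)\geq r_0^\gamma\int_{|v-v_*|\geq r_0}f(t,x,v_*)\ud v_*\geq\frac{r_0^\gamma}2\Big(1-\frac14-\frac14\Big)=4c_*.\qedhere
\]
\end{proof}

\subsection{Large velocities}
In the rescaled variables, the injected and the scattered particles travel at speeds of order $\kappa$. The fraction of particles with velocity $v$ that survives the absorption is at most
\[
p_\kappa(v):=\sup_{x\in\T^d}\exp\Big(-\int\alpha(s)\chi(x+\kappa sv)\ud s\Big)\leq1.
\]

\begin{proposition}\label{prop:absorb}
For every nonnegative $W\in L^1(\R^d)$,
\[
\limsup_{\kappa\to\infty}\int p_\kappa W\ud v\leq\tau'\int W\ud v.
\]
\end{proposition}

\begin{proof}
We have $p_\kappa\leq\min\{1,\exp(-1/\tau'+D_\kappa^\alpha)\}$. By Lemma \ref{lem:average}, the right-hand side tends almost everywhere to $e^{-1/\tau'}\leq\tau'$. We conclude by dominated convergence.
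\end{proof}

\subsection{Description of the reference trajectory}\label{sec:reference}
Given $\delta_0,V_0>0$, define for $n\geq0$
\[
\delta_n:=\lambda^n\delta_0,\qquad V_n:=R^nV_0,\qquad\ell_n:=\delta_nV_n^\gamma=\lambda^{-n/2}\ell_0.
\]
Let $t_0:=0$ and $t_{n+1}:=t_n+\tau/\ell_n$. These times increase to
\begin{equation}\label{eq:Tstar}
T_*:=\frac{\tau}{(1-\lambda^{1/2})\,\delta_0V_0^\gamma},\qquad\text{and}\qquad T_*-t_n=\lambda^{n/2}T_*.
\end{equation}
On $[t_n,t_{n+1}]$, we define $(a,S)$ from \eqref{eq:stage} by the formulas \eqref{eq:scalingcontrol}, with $(\delta_n,V_n,t_n)$ in place of $(\delta,V,t_0)$. These functions are nonnegative and supported in $\omega$. They vanish near each $t_n$, so they are smooth on $[0,T_*)$.

The reference trajectory is the solution of \eqref{eq:B} with $G=S-af$ and $f_0=0$. We shall see in Section 5 that, for suitable $\delta_0$ and $V_0$, it returns to zero at time $T_*$, and that the same feedback brings the given datum to zero as well.

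\section{Fixed point argument}
Let $0<\beta_1<\beta_0$ and $\tau_1,\eps,K_1>0$. Set
\[
\beta(t):=\beta_0-(\beta_0-\beta_1)\frac t{\tau_1},\qquad\Lambda:=\tau_1(\beta_0-\beta_1)^{-\gamma/2},
\]
and $\tn g:=\sup_{0\leq t\leq\tau_1}N^\eps_{\beta(t)}(g(t))$. Since $\gamma\leq1$, we have $\int_0^t(\beta(s)-\beta(t))^{-\gamma/2}\ud s\leq2\Lambda$. Hence, if $\mathcal B(g,h)$ denotes any of $Q^+(g,h)$, $g\nu[h]$ and $Q(g,h)$, then \eqref{eq:Q1} gives
\begin{equation}\label{eq:bilinear}
\int_0^tN^\eps_{\beta(t)}\big(\mathcal B(g,h)(s)\big)\ud s\leq2C_0\Lambda\,\tn g\,\tn h,\qquad0\leq t\leq\tau_1.
\end{equation}

\subsection{Definition of the operator}
Let $\kappa>0$, and let $f_0,S,a$ be continuous and nonnegative. Assume that
\begin{equation}\label{eq:hyp}
N^\eps_{\beta_0}(f_0)+\int_0^{\tau_1}N^\eps_{\beta_0}(S(t))\ud t\leq K_1,\qquad K_1\Lambda\leq c_0.
\end{equation}
Let $\mathscr S$ be the set of continuous functions $g\geq0$ on $[0,\tau_1]\times\T^d\times\R^d$ with $\tn g\leq2K_1$. It is complete for the norm $\tn\cdot$. For $g\in\mathscr S$, let $\V[g]$ be the solution $f$ of
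\[
\partial_tf+\kappa v\cdot\nabla_xf+(\nu[g]+a)f=Q^+(g,g)+S,\qquad f(0)=f_0.
\]
By \eqref{eq:duhamel}, $\V[g]$ is continuous and nonnegative.

\subsection{Existence of a fixed point}
\begin{proposition}\label{prop:existence}
Under \eqref{eq:hyp}, equation \eqref{eq:Bk} has a regular solution $f\geq0$ on $[0,\tau_1]$, with $f(0)=f_0$ and $\tn f\leq2K_1$. If $\hat f_0\geq0$ also satisfies \eqref{eq:hyp}, the corresponding solutions satisfy
\begin{equation}\label{eq:lipschitz}
\tn{f-\hat f}\leq2N^\eps_{\beta_0}(f_0-\hat f_0).
\end{equation}
\end{proposition}

These bounds do not depend on $\kappa$ or $a$.

\begin{proof}
By \eqref{eq:linear} and \eqref{eq:bilinear},
\[
\tn{\V[g]}\leq K_1+8C_0\Lambda K_1^2\leq2K_1,
\]
so $\V$ maps $\mathscr S$ into itself. Let $\hat\V$ be the operator associated with $\hat f_0$, and let $g,\hat g\in\mathscr S$. The difference $u:=\V[g]-\hat\V[\hat g]$ solves
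\[
\partial_tu+\kappa v\cdot\nabla_xu+(\nu[g]+a)u=Q^+(g-\hat g,g)+Q^+(\hat g,g-\hat g)-\hat\V[\hat g]\,\nu[g-\hat g].
\]
Therefore
\[
\tn u\leq N^\eps_{\beta_0}(f_0-\hat f_0)+12C_0\Lambda K_1\tn{g-\hat g}\leq N^\eps_{\beta_0}(f_0-\hat f_0)+\tfrac12\tn{g-\hat g}.
\]
Taking $\hat f_0=f_0$ shows that $\V$ is a contraction. Applying the inequality to the two fixed points gives \eqref{eq:lipschitz}.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{prop:uniqueness}
Let $a\geq0$ and $S$ be continuous. Two regular solutions of \eqref{eq:Bk} on a compact interval, of arbitrary sign, coincide if they have the same initial value.
\end{proposition}

\begin{proof}
Choose $\beta_0,K_1>0$ such that both solutions $f,\hat f$ are bounded by $K_1$ in the norm $N^1_{\beta_0}$ on the whole interval. Take $\eps=1$ and $\beta_1=\beta_0/2$. The difference $u$ solves
\[
\partial_tu+\kappa v\cdot\nabla_xu+au=Q(u,f)+Q(\hat f,u).
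\]
By \eqref{eq:linear} and \eqref{eq:bilinear}, $\tn u\leq4C_0\Lambda K_1\tn u$. Thus $u=0$ on an initial interval whose length depends only on $\beta_0$ and $K_1$. Repeating the argument covers the whole interval.
\end{proof}

Taking $a=0$ and $S=1_\omega G$ gives uniqueness for the open-loop problem \eqref{eq:B}.

\section{End of the proof}
\subsection{The effect of one stage}
The next proposition is the key estimate. Its uniformity in $\eps$ allows for data that are very concentrated on the velocity scale of the injected gas.

\begin{proposition}\label{prop:stage}
There exist $m,\eps_0\in(0,1]$, $\tau'\in(0,\tau/4)$ and $\kappa_0>0$, depending only on $d,\gamma,b,\chi,Z$, with the following property. Let $\kappa\geq\kappa_0$ and $0<\eps\leq\eps_0$, and let $f_0\geq0$ be continuous with $N^\eps_1(f_0)\leq m$. Then the stage has a regular solution $f\geq0$ with $f(0)=f_0$, and
\begin{equation}\label{eq:contraction}
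\sup_{0\leq t\leq\tau}N^\eps_{1/R}(f(t))\leq2K,\qquad N^\eps_{1/R^2}(f(\tau))\leq\lambda m.
\end{equation}
\end{proposition}

\begin{proof}
Put $\beta_1:=R^{-1}$, $\beta_2:=R^{-3/2}$ and $\beta_3:=R^{-2}$. Let $m,\eps\leq1$. The constants below do not depend on $m,\eps,\tau',\kappa$ or $f_0$. Only those written $C_{\theta_0}$ depend on $\theta_0$.

\smallskip
\noindent\emph{Step 1. Comparison with the solution starting from vacuum.}
By \eqref{eq:tau} and the definition of $K$, Proposition \ref{prop:existence} applies with $\beta_0=1$, $\tau_1=\tau$ and $K_1=K$. It provides $f$ and the first bound in \eqref{eq:contraction}.

Let $F$ be the solution of the stage with zero datum, and let $h:=f-F$. By Proposition \ref{prop:uniqueness}, $F$ does not depend on the value of $\eps$ used to construct it. We use Proposition \ref{prop:existence} once with the value $1$ and once with the given $\eps$, and obtain
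\begin{equation}\label{eq:Fh}
N^1_{\beta_1}(F(t))\leq2K,\qquad N^\eps_{\beta_1}(h(t))\leq2m,\qquad0\leq t\leq\tau.
\end{equation}

\smallskip
\noindent\emph{Step 2. Splitting of the gain term.}
Write $Q^+(f,f)=\Gamma_1+\Gamma_2$, with
\[
\Gamma_1:=Q^+(h,h)+Q^+_<(h,F),\qquad\Gamma_2:=Q^+(F,f)+Q^+_>(h,F).
\]
By \eqref{eq:Q1}, \eqref{eq:Q2} and \eqref{eq:Fh},
\begin{equation}\label{eq:G1}
N^\eps_{\beta_2}(\Gamma_1(t))\leq C\big(m+\varpi(\theta_0)\big)m.
\end{equation}
To bound $\Gamma_2$, we use \eqref{eq:Q1} for the first term and \eqref{eq:Q3} for the second. In both, the supremum norm falls on $F$, while $f$ and $h$ appear only through the norm $\|\cdot\|_{1,\beta_1}$. Hence
\begin{equation}\label{eq:G2}
|\Gamma_2(t,x,v)|\leq C_{\theta_0}e^{-\beta_2|v|^2}.
\end{equation}

\smallskip
\noindent\emph{Step 3. The final state.}
Let $\kappa\geq\kappa_1$. We apply \eqref{eq:duhamel} at time $\tau$, with $A=\nu[f]+\tilde a$ and $q=\Gamma_1+\Gamma_2+\tilde S$. Since $\beta_1\geq1/2$, Proposition \ref{prop:hit} applies and gives
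\[
E(0,\tau)\leq e^{-2c_*\tau}=\lambda^2.
\]
For $s\leq\tau-\tau'$ we have $E(s,\tau)\leq p_\kappa(v)$, and this range of times contains the support of $\tilde S$. For the remaining times we use $E\leq1$. With \eqref{eq:G2}, this yields
\[
f^\sharp(\tau,v)\leq\lambda^2f_0^\sharp(v)+\int_0^\tau\Gamma_1^\sharp(s,v)\ud s+C_{\theta_0}\big(p_\kappa(v)+\tau'\big)e^{-\beta_2|v|^2}.
\]
Let $W(v):=e^{-(\beta_2-\beta_3)|v|^2}$. Taking the norm $N^\eps_{\beta_3}$ and using \eqref{eq:G1}, we find
\[
N^\eps_{\beta_3}(f(\tau))\leq\lambda^2m+C\big(m+\varpi(\theta_0)\big)m+C_{\theta_0}\Big(\int p_\kappa W\ud v+\tau'+\eps\Big).
\]
We first fix $\theta_0$ and $m$ so that the second term is at most $(\lambda-\lambda^2)m/2$. By Proposition \ref{prop:absorb}, we can then fix $\tau'$ and $\eps_0$ small, and finally $\kappa_0\geq\kappa_1$ large, so that the third term obeys the same bound for all $\eps\leq\eps_0$ and $\kappa\geq\kappa_0$. This proves \eqref{eq:contraction}.
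\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $\gamma=1$, set $\eps_*:=m/\kappa_0$.

\smallskip
\noindent\emph{Step 1. Choice of the first scale.}
We claim that there are $\delta_0,V_0,\bar\eps>0$ such that
\begin{equation}\label{eq:init}
N^{\bar\eps}_{1/V_0^2}(f_0)\leq m\delta_0,\qquad\frac{V_0^{1-\gamma}}{\delta_0}\geq\kappa_0,\qquad\bar\eps\,V_0^{-d}\leq\eps_0,\qquad T_*\leq T,
\end{equation}
where $T_*$ is given by \eqref{eq:Tstar}.

If $\gamma<1$, take $\bar\eps=1$ and $\delta_0:=m^{-1}N^1_{\beta_{\rm in}/2}(C_{\rm in}e^{-\beta_{\rm in}|v|^2})$. All four conditions then hold for $V_0$ large.

If $\gamma=1$, take $\delta_0:=1/\kappa_0$. By \eqref{eq:data}, there is $\bar\eps>0$ with
\[
\|f_0\|_{1,0}+\bar\eps\,\|f_0\|_{\infty,\beta_{\rm in}}<m\delta_0.
\]
By dominated convergence, $\|f_0\|_{1,1/V_0^2}\to\|f_0\|_{1,0}$ as $V_0\to\infty$. So \eqref{eq:init} again holds for $V_0$ large.

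\smallskip
\noindent\emph{Step 2. Iteration.}
We use the feedback $G=S-af$ of Section \ref{sec:reference}. Suppose that $f\geq0$ has been constructed up to time $t_n$ and that
\begin{equation}\label{eq:induction}
N^{\bar\eps}_{1/V_n^2}(f(t_n))\leq m\delta_n.
\end{equation}
This holds for $n=0$. The scaling \eqref{eq:scaling}, with parameters $(\delta_n,V_n,t_n)$, turns the problem on $[t_n,t_{n+1}]$ into a stage with
\[
\kappa=V_n^{1-\gamma}/\delta_n\geq V_0^{1-\gamma}/\delta_0\geq\kappa_0.
\]
By \eqref{eq:scalingnorm}, its datum satisfies the hypothesis of Proposition \ref{prop:stage} with $\eps=\bar\eps\,V_n^{-d}\leq\eps_0$. So $f$ extends to $[t_n,t_{n+1}]$ as a nonnegative regular solution, and
\begin{equation}\label{eq:onstage}
N^{\bar\eps}_{1/(RV_n^2)}(f(t))\leq2K\delta_n,\qquad t_n\leq t\leq t_{n+1}.
\end{equation}
Since $RV_n=V_{n+1}$ and $\lambda\delta_n=\delta_{n+1}$, the second bound in \eqref{eq:contraction} is precisely \eqref{eq:induction} at rank $n+1$. This defines $f$ on $[0,T_*)$. Uniqueness follows from Proposition \ref{prop:uniqueness}.

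\smallskip
\noindent\emph{Step 3. Behaviour at $T_*$.}
For $t\in[t_n,t_{n+1}]$, \eqref{eq:Tstar} shows that $T_*-t$ is comparable to $\lambda^{n/2}$. Thus, up to constants independent of $n$,
\[
\delta_n\asymp(T_*-t)^2,\qquad V_n^\gamma\asymp(T_*-t)^{-3},\qquad\ell_n\asymp(T_*-t)^{-1}.
\]
From \eqref{eq:onstage} we get
\[
\|f(t)\|_{L^1\cap L^\infty}\leq C\delta_n,\qquad\iint|v|^kf(t)\ud x\ud v\leq C_k\delta_nV_n^k.
\]
By \eqref{eq:scalingcontrol}, $a\leq C\ell_n$ and $\|S(t)\|_{L^1\cap L^\infty}\leq C\ell_n\delta_n$. This proves \eqref{eq:rates} and \eqref{eq:moments}.

Finally, \eqref{eq:Q1} with $\beta'=0$ and $\beta=1/(RV_n^2)$ gives
\[
\|Q^+(f,f)(t)\|_{L^1\cap L^\infty}+\|(f\nu[f])(t)\|_{L^1\cap L^\infty}\leq CV_n^\gamma\delta_n^2\leq C(T_*-t).
\]
Extend $f$ and $G$ by zero to $[T_*,T]$. Then $f$, $G$, $Q^+(f,f)$ and $f\nu[f]$ are continuous on $[0,T]\times\T^d\times\R^d$, and the equation holds along every line on all of $[0,T]$. \qed

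\subsection{Proof of Theorem \ref{thm:obstruction}}\label{sec:obstruction}
Choose $r>0$ such that
\[
\phi:=\min(f_0,1)\,1_{\mathcal U}\,1_{|v|\leq r}
\]
has positive integral $m_0$. Let $I(t)$ be the integral in \eqref{eq:lower}, which we may assume to be finite. Set
\[
J(x,v):=\int_0^t\nu[f](s,x+sv,v)\ud s.
\]
Since $\gamma>-d$, we have $\int_{|v|\leq r}|v-v_*|^\gamma\ud v\leq C_r(1+|v_*|)^{\gamma_+}$. Translation invariance in $x$ and Fubini's theorem then give
\[
\int_{|v|\leq r}\int_{\T^d}J\ud x\ud v\leq C_rI(t).
\]
In particular, $J$ is finite almost everywhere on the support of $\phi$.

The control vanishes along the lines issued from $\mathcal U$, and $Q^+(f,f)\geq0$. Hence $f(t,x+tv,v)\geq\phi(x,v)e^{-J(x,v)}$ almost everywhere. By Jensen's inequality,
\[
\|f(t)\|_{L^1}\geq\iint\phi\,e^{-J}\geq m_0\exp\Big(-\frac1{m_0}\iint\phi J\Big)\geq m_0\,e^{-C_rI(t)/m_0}.\qed
\]

\section{From vacuum to equilibrium}
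This section proves Theorem \ref{thm:maxwellian}. By Theorem \ref{thm:main}, it is enough to start from the vacuum at time $0$. By \eqref{eq:scaling} with $V=\Theta^{1/2}$ and $\delta=V^{1-\gamma}$, we may assume $\Theta=1$. Let $\mu:=\mu_{1,1}$, and let $X$ be the space of continuous functions with finite norm
\[
\|h\|_X:=\sup_{x,v}\,(1+|v|^2)^{5/2}\mu(v)^{-1/2}|h(x,v)|.
\]
Let $\Pi h$ be the linear combination of $\mu$, $v_i\mu$ and $|v|^2\mu$, with constant coefficients, that has the same total mass, momentum and energy as $h$.

We first approach a Maxwellian of very low density. Injection alone leaves an error on the lines that miss $\omega$. This error is small in $L^1_vL^\infty_x$ but not in $L^\infty$, and collisions are needed to remove it. The argument is close in spirit to \cite{DHWY}.

\begin{proposition}\label{prop:fill}
Let $\zeta>0$. There exist $\eta_1\in\C_c^\infty(0,1)$, with $\eta_1\geq0$ and $\int\eta_1=1$, and $t_*>1$ such that the following holds for all large $\kappa$. The solution of \eqref{eq:Bk} with $a=0$, $S=\eta_1\chi\mu$ and $f(0)=0$ is regular and nonnegative on $[0,t_*]$, and
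\[
\|f(t_*)-\mu\|_X\leq\zeta,\qquad\Pi(f(t_*)-\mu)=0.
\]
\end{proposition}

\begin{proof}
Let $h:=f-\mu$ and $K_1:=1+\|\chi\|_\infty N^1_{0.45}(\mu)$. Let $L>1$ and $\eps\in(0,1)$ be parameters.

\smallskip
\noindent\emph{Step 1. Injection.}
Take $\eta_1$ supported in $(0,\tau_1)$, with $\tau_1<1$ small. Proposition \ref{prop:existence}, with weights decreasing from $0.45$ to $0.4$, gives a solution on $[0,\tau_1]$ with $N^1_{0.4}(f)\leq2K_1$. By \eqref{eq:duhamel} with $A=0$ and by \eqref{eq:bilinear},
\[
\|h(\tau_1)\|_{1,0.4}\leq C\tau_1+\int e^{0.4|v|^2}\mu\,D_\kappa^{\eta_1}\ud v,\qquad\|h(\tau_1)\|_{\infty,0.4}\leq3K_1.
\]
If $\tau_1$ is small and then $\kappa$ is large, the first norm is at most $\eps$, by Lemma \ref{lem:average}. Hence $N^\eps_{0.4}(h(\tau_1))\leq4K_1\eps$.

\smallskip
\noindent\emph{Step 2. Stability on a long interval.}
Set $t_*:=\tau_1+L$. Divide $[\tau_1,t_*]$ into $n$ equal parts, and let the weight decrease by $0.05/n$ on each of them. We choose $n=n(L)$ so that
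\[
K_1\frac Ln\Big(\frac{0.05}n\Big)^{-\gamma/2}\leq c_0.
\]
The function $\mu$ is a stationary solution, and $N^\eps_{0.4}(\mu)\leq K_1-1$. If $2^{n+2}K_1\eps\leq1$, we can therefore apply Proposition \ref{prop:existence} and \eqref{eq:lipschitz} $n$ times. The solution exists up to $t_*$, and $N^\eps_{0.35}(h)\leq2^{n+2}K_1\eps$ on $[\tau_1,t_*]$. In other words,
\begin{equation}\label{eq:hL}
\|h(t)\|_{1,0.35}\leq C_L\eps,\qquad\|h(t)\|_{\infty,0.35}\leq C_L.
\end{equation}

\smallskip
\noindent\emph{Step 3. Damping.}
Let $2c_1:=\inf_v\int_{|v-v_*|\geq1}\mu(v_*)\ud v_*>0$. If $C_L\eps\leq c_1$, then \eqref{eq:hL} gives $\nu[f]\geq c_1$ on $[\tau_1,t_*]$. On this interval,
\[
\partial_th+\kappa v\cdot\nabla_xh+\nu[f]h=Q^+(h,h)+Q(\mu,h)+Q^+_>(h,\mu)+Q^+_<(h,\mu).
\]
We estimate the right-hand side by Lemma \ref{lem:Q} and \eqref{eq:hL}. Then \eqref{eq:duhamel} gives
\[
\|h(t_*)\|_{\infty,0.3}\leq3K_1e^{-c_1L}+C_L'\Big(\eps\big(\sin\tfrac{\theta_0}2\big)^{-3}+\varpi(\theta_0)\Big).
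\]
Choosing $L$, $\theta_0$ and $\eps$ in this order makes this as small as we wish. Since $0.3>1/4$, this norm controls $\|\cdot\|_X$. Finally, $\Pi h(t_*)=0$ follows from the conservation laws and $\int\eta_1=\int\chi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maxwellian}]
Let $\zeta_r$ be the radius given by Proposition \ref{prop:stability} in the Appendix. Apply Proposition \ref{prop:fill} with $\zeta=\zeta_1$ and with $\kappa=N\geq1/\rho$ a large integer, and call the solution $\tilde f$.

The datum $\tilde f(t_*,Nx,v)$ satisfies the hypotheses of Proposition \ref{prop:stability} with $r=1$ and $\varrho\equiv1$. By uniqueness, the resulting solution is $N^{-1}\Z^3$-periodic in $x$. It thus has the form $\tilde f(t_*+t,Nx,v)$, where $\tilde f$ continues to solve \eqref{eq:Bk} with $\kappa=N$. Consequently,
\[
f(t,x,v):=N^{-1}\tilde f(t/N,x,v)
\]
is a global nonnegative solution of \eqref{eq:B}, with a smooth control of compact support in time. It converges to $\mu/N$ in $X$, and has the same moments as $\mu/N$ once the control has stopped.

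We now raise the density in small steps, in the manner of the quasi-static deformations of \cite{CT}. Cover $[1/N,\rho]$ by finitely many intervals $(r_j-\zeta_{r_j}/2,\,r_j+\zeta_{r_j}/2)$, and let $\zeta_*:=\min_j\zeta_{r_j}$. Suppose that $f$ converges to $s\mu$, with the same moments, for some $s<\rho$ in the $j$-th interval. Wait until the control has stopped and $\|f-s\mu\|_X\leq\zeta_*$, and take this time as the new origin.

Let $\Delta:=\min(\zeta_*/6,\rho-s)$. Let $\varrho$ increase from $s$ to $s+\Delta$, with $\varrho'\in\C_c^\infty(0,1)$ and $\varrho'\leq2\Delta$. Proposition \ref{prop:stability} applies with $r=r_j$, and the new solution converges exponentially to $(s+\Delta)\mu$. After finitely many steps the limit is $\rho\mu$. Nothing in this construction depends on $f_0$ or $T$.
\end{proof}

\section{Conclusion and perspectives}
For cutoff kernels with $-d<\gamma<1$ and $\overline\omega\neq\T^d$, Theorems \ref{thm:main} and \ref{thm:obstruction} answer the question of null-controllability by nonnegative solutions of bounded mass. If $\gamma>0$ it holds globally, in any time and from any open set. If $\gamma\leq0$ it fails even locally. For $\gamma=1$ it holds when the density is small, with no restriction on the amplitude or the temperature of the datum.

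Hard spheres of large density are not covered. Their mean free path does not grow with the speed, so one expects each fast particle to start a cascade of collisions that heats the gas before it can be absorbed. Following such a cascade seems to require large-data estimates that are not available.

Theorem \ref{thm:maxwellian} reaches the equilibrium only asymptotically. We do not know whether smooth data can be steered exactly to a Maxwellian. For rough data, the propagation of singularities \cite{BD} suggests a negative answer when the energy stays bounded. Kernels without cutoff and the Landau equation call for other ideas, since their gain and loss terms cannot be separated.

\appendix
\section{The Boltzmann equation near a Maxwellian}
We keep the assumptions of Theorem \ref{thm:maxwellian} and the notation of Section 6. Write
\[
\mathcal Lh:=Q(\mu,h)+Q(h,\mu)=-\nu_\mu h+\mathcal Kh,
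\]
where $\nu_\mu:=\nu[\mu]$ is comparable to $(1+|v|)^\gamma$. We use the following facts from the linear theory, which go back to Grad and to Ukai \cite{Ukai}. In this form they are found in \cite[Sections 2 and 4.1]{DHWY}; the case $r\neq1$ is the same statement for the kernel $rb$.

\begin{proposition}[\cite{DHWY}]\label{prop:known}
The operator $\mathcal K$ is bounded on $X$. For each $r>0$ there are $C,c_r>0$ such that the solution $U_r(t)h_0$ of $\partial_th+v\cdot\nabla_xh=r\mathcal Lh$, $h(0)=h_0$, satisfies
\[
\|U_r(t)h_0\|_X\leq Ce^{-c_rt}\|h_0\|_X\qquad\text{whenever }\Pi h_0=0.
\]
\end{proposition}

The next statement is a standard consequence. We include the proof because we need a source term and local uniformity in the density.

\begin{proposition}\label{prop:stability}
For each $r>0$ there is $\zeta_r\in(0,r)$ with the following property. Let $\varrho\in\C^\infty([0,\infty))$ be nondecreasing and constant on $[1,\infty)$, with $|\varrho-r|+\varrho'\leq\zeta_r$. Let $f_0\geq0$ satisfy
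\[
\|f_0-\varrho(0)\mu\|_X\leq\zeta_r,\qquad\Pi(f_0-\varrho(0)\mu)=0.
\]
Then \eqref{eq:B} with $G=\varrho'(t)\chi(x)\mu(v)$ has a global regular solution $f\geq0$. Moreover, $\Pi(f-\varrho\mu)=0$, and $\|f(t)-\varrho(t)\mu\|_X$ decays exponentially.
\end{proposition}

\begin{proof}
Let $c:=\frac12\min(c_r,\,r\inf\nu_\mu)$ and $[u]:=\sup_{t\geq0}e^{ct}\|u(t)\|_X$. Consider first
\[
\partial_tu+v\cdot\nabla_xu=r\mathcal Lu+q,\qquad\Pi u(0)=0,\quad\Pi q=0.
\]
We claim that
\begin{equation}\label{eq:inhom}
[u]\leq C\big(\|u(0)\|_X+[q/\nu_\mu]\big).
\end{equation}
Let $u_1$ solve $\partial_tu_1+v\cdot\nabla_xu_1+r\nu_\mu u_1=q$ with $u_1(0)=0$. By \eqref{eq:duhamel}, $[u_1]\leq(2/r)[q/\nu_\mu]$. The remainder is
\[
u_2(t):=u(t)-u_1(t)=U_r(t)u(0)+r\int_0^tU_r(t-s)\mathcal Ku_1(s)\ud s.
\]
Since $\Pi$ commutes with $U_r$, Proposition \ref{prop:known} bounds $[(I-\Pi)u_2]$ by the right-hand side of \eqref{eq:inhom}. The conservation laws give $\Pi u=0$, so that $\Pi u_2=-\Pi u_1$. This proves \eqref{eq:inhom}.

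Next, the relations $\mu(v')\mu(v_*')=\mu(v)\mu(v_*)$ and $1+|v|^2\leq(1+|v'|^2)(1+|v_*'|^2)$ give
\[
\|Q(g,h)/\nu_\mu\|_X\leq C\|g\|_X\|h\|_X.
\]
The function $h=f-\varrho\mu$ must solve the linear problem above with
\[
q=(\varrho-r)\mathcal Lh+Q(h,h)+\varrho'(\chi-1)\mu,
\]
and this source satisfies $\Pi q=0$. By \eqref{eq:inhom}, the corresponding map $h\mapsto u$ obeys
\begin{align*}
[u]&\leq C\big(\zeta_r+\zeta_r[h]+[h]^2\big),\\
[u-\hat u]&\leq C\big(\zeta_r+[h]+[\hat h]\big)[h-\hat h].
\end{align*}
For $\zeta_r$ small, it is a contraction on the ball $[h]\leq2C\zeta_r$ of continuous functions. Its fixed point gives the solution.

It remains to check the sign. We have $|f|\leq Ce^{-|v|^2/4}$ for all times. If $f(t_0)\geq0$, then Proposition \ref{prop:existence}, with $\beta_0=1/5$ and $\beta_1=1/10$, gives a nonnegative regular solution on an interval starting at $t_0$, of length independent of $t_0$. By Proposition \ref{prop:uniqueness} it coincides with $f$. Hence $f\geq0$ for all times.
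\end{proof}

\end{document}
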